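\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,amscd}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{theo}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\TMF}{\mathrm{TMF}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Nat}{\operatorname{Nat}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\QCoh}{\operatorname{QCoh}}
\newcommand{\colim}{\operatorname*{colim}}

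\title{Elliptic cohomology and Tambara functors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that equivariant topological modular forms, as a global ring spectrum for the family of finite groups, is ultra-commutative. In particular $\TMF_G$ has multiplicative norms for every finite group $G$, and its zeroth homotopy groups form a Tambara functor. The norms are given by isogenies of elliptic curves. Once a prime is inverted, this description and the Adams operations determine the structure up to a contractible choice.
\end{abstract}

\maketitle

\section*{Introduction}

In \cite{Tambara} Tambara wrote down the laws obeyed by multiplicative transfers, or norms. Brun \cite{Brun1} discovered that the Witt vectors of Dress and Siebeneicher \cite{DS} describe the universal norms on a commutative ring. He also showed that the zeroth homotopy groups of a commutative ring $G$-spectrum form a Tambara functor \cite{Brun2}, and he asked whether all Tambara functors arise in this way. Ullman \cite{Ullman} answered this with Eilenberg--Mac Lane spectra.

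It is a different matter to decide whether a given equivariant cohomology theory has norms. For cohomotopy, $K$-theory and bordism they come from geometry. These theories are even \emph{ultra-commutative} in the sense of Schwede \cite{Schwede}: they have norms for all groups, coherently compatible with all homomorphisms. No geometric model is known for equivariant elliptic cohomology. The work of Lurie \cite{Ell3}, Gepner and Meier \cite{GM}, and Gepner, Linskens and Pol \cite{GLP} produces an $E_\infty$-algebra $\TMF$ in global spectra, but such a structure contains no norms. The conjecture that it is ultra-commutative is recorded by Balderrama, Davies and Linskens in \cite{BDL}. Our first aim is to prove this conjecture for finite groups.

\begin{theo}\label{main}
The global $E_\infty$-ring $\TMF$, for the family of finite groups, underlies an ultra-commutative ring spectrum. In particular, for every finite group $G$ the spectrum $\TMF_G$ is represented by a strictly commutative ring $G$-spectrum, and $S\mapsto \TMF^0_G(S\times Z)$ is a Tambara functor for every $G$-space $Z$.
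\end{theo}

Our second aim is to compute the norms. Let $Y$ be a finite groupoid and $W$ a finite complex. A class $a\in\TMF^0(Y\times W)$ has a \emph{character}, which assigns an element $a(\Lambda,\gamma)\in H^{\mathrm{even}}(W;\C)$ to each lattice $\Lambda\subset\C$ and each map $\gamma:B\Lambda^\vee\to Y$, where $\Lambda^\vee=\Hom(\Lambda,\Z)$. For $Y=BG$ this is a modular function attached to each commuting pair in $G$. A finite covering $\pi:Y'\to Y$ pulls back along $\gamma$ to a disjoint union of spaces $B\Lambda_i^\vee$, with lattices $\Lambda_i\supseteq\Lambda$ and maps $\gamma_i:B\Lambda_i^\vee\to Y'$.

\begin{theo}\label{formula}
The structure in theorem \ref{main} can be chosen so that the norm along every finite covering $\pi$ satisfies, for all spheres $W$,
\begin{equation}\label{iso}
(N_\pi a)(\Lambda,\gamma)=\prod_i a(\Lambda_i,\gamma_i).
\end{equation}
For every non-empty finite set $\Sigma$ of primes, the space of ultra-commutative structures on $\TMF[\Sigma^{-1}]$ that satisfy \eqref{iso} and are equivariant for the Adams operations $\psi^\ell$, $\ell\in\Sigma$, is contractible.
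\end{theo}

Brun's Teichm\"uller homomorphism is therefore available in elliptic cohomology. We write $\phi_H:\W_G(R)\to R$ for the ghost component at a subgroup $H$.

\begin{theo}\label{witt}
For every finite group $G$ there is a ring homomorphism $t:\W_G(\pi_0\TMF)\to\pi_0^G\TMF$ with
\[ t(x)(\Lambda,\gamma)=\phi_H(x)(\Lambda_\gamma). \]
Here $H$ is the image of $\gamma:\Lambda^\vee\to G$, and $\Lambda_\gamma$ is the lattice dual to its kernel.
\end{theo}

The idea that power operations are isogenies is due to Ando \cite{Ando} and Ando, Hopkins and Strickland \cite{AHS}, who worked with Morava $E$-theory. Section \ref{frob} adapts their argument. Formula \eqref{iso} is the one found by Ganter \cite{Ganter1,Ganter2} in Morava $E$-theory and Tate $K$-theory, and by Barthel, Berwick-Evans and Stapleton \cite{BBS} over $\C$. When the group order is invertible, normed rings are just diagrams of geometric fixed points \cite{Wimmer,BDL}. The difficulty lies at the primes dividing the order, where the isogenies have to be identified, coherently, with maps into Tate constructions. We obtain the coherence from the Serre--Tate theorem. It leaves a rational ambiguity, which the Adams operations remove. We do not treat compact Lie groups of positive dimension.

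Section \ref{prereq} recalls the results we use. Section \ref{free} explains how to add norms one subgroup at a time. Section \ref{norm} derives theorems \ref{main} and \ref{formula} from two propositions, which are proved in sections \ref{rigid} and \ref{frob}. Theorem \ref{witt} is proved in section \ref{wittsec}.

\section{Prerequisites}\label{prereq}

Groups are finite, categories are $\infty$-categories, and ring spectra are $E_\infty$. Even periodic means even and weakly periodic. For an abelian group $L$ we put $\hat L=\Hom(L,\Q/\Z)$.

Let $\E^G$ be the category of $E_\infty$-algebras in genuine $G$-spectra, which we call \emph{naive $G$-rings}. Let $\N^G$ be the category of \emph{normed $G$-rings}, modelled by strictly commutative ring $G$-spectra \cite{HHR,LLP}. The forgetful functor $U:\N^G\to\E^G$ is conservative and preserves limits and colimits. If $R$ is normed, then so are $F(Z_+,R)$ for a $G$-space $Z$, and $R[1/n]$ for an integer $n\geq1$ \cite{HH}. For $K\le H$ there is a \emph{geometric norm}
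\[ \nu_K^H:\Phi^KR\simeq\Phi^HN_K^HR\to\Phi^HR. \]
These ring maps make $G/H\mapsto\Phi^HR$ a covariant functor $\Phi R$ on the orbit category \cite{Wimmer,BDL}. Write $\varphi_J$ for restriction to $J$ followed by $\pi_0^JR\to\pi_0\Phi^JR$. For $G$ abelian and $J,K\le H$, the double coset formula reads
\begin{equation}\label{dc}
\varphi_JN_K^H(a)=\prod_{h\in H/JK}\nu_{J\cap K}^J\,\varphi_{J\cap K}(ha).
\end{equation}

A map $f:BL\to BG$ induces limit preserving functors $f_*:\N^L\to\N^G$ and $f_*:\E^L\to\E^G$, compatible with $U$. The Tambara functor of $f_*R$ is that of $R$ evaluated on restricted $G$-sets. An ultra-commutative ring is a family $R_G\in\N^G$ with coherent maps $R_G\to f_*R_L$, whose adjoints are equivalences when $f$ is injective \cite{LLP}. A global $E_\infty$-ring is the same thing with $\E$ in place of $\N$ \cite{LNP}.

An elliptic curve $E$ over a ring spectrum $B$ is a strict elliptic curve in the sense of \cite{Ell1}. Its points $E(B')$, for $B$-algebras $B'$, are connective $\Z$-modules. For a $\Z$-module $V$ put $V^t=\tau_{\ge0}\operatorname{fib}(V\to V\otimes\Q)$, so that $E^t=\bigoplus_\ell E[\ell^\infty]$. A map $\Z[2]\to E(B)$ has a Bott map $\omega_E\to\Sigma^{-2}B$, natural in $E$. It is an \emph{orientation} if the Bott map is an equivalence. Oriented elliptic curves form an even periodic stack $\M$ with global sections $\TMF$, whose underlying stack is the classical moduli stack \cite{Ell2}.

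\begin{thm}[Lurie]\label{ST}
Let $B$ be a ring spectrum with $p$-complete homotopy groups. An elliptic curve over $B$ is the same as an elliptic curve over $\pi_0B$ together with a lift of its $p$-divisible group to $B$.
\end{thm}

This is the Serre--Tate theorem \cite[Theorem 7.0.1]{Ell1}, applied along the Postnikov tower of $\tau_{\ge0}B$.

\begin{thm}[Mathew--Meier \cite{MM}]\label{affine}
Taking global sections is a symmetric monoidal equivalence from $\QCoh(\M)$ to $\TMF$-modules. The classical moduli stack of elliptic curves is affine over that of formal groups.
\end{thm}

\begin{lem}\label{points}
Let $B$ be a ring spectrum.
\begin{enumerate}
\item[(i)] If $B$ is even periodic and $\mathcal X$ is affine over $\M$, then $\mathcal X\times\Spec B$ is affine with ring of functions $\Gamma(\mathcal X)\otimes B$. Hence $\mathcal X(B)\simeq\Map(\Gamma(\mathcal X),B)$.
\item[(ii)] Let $E$ be an elliptic curve over $B$. If the homotopy groups of $B$ are derived $p$-complete, or are $\Z[1/\ell]$-modules, then the same holds for $\pi_nE(B)$, $n\ge1$.
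\end{enumerate}
\end{lem}

\begin{proof}
By Landweber exactness, the stack underlying $\M\times\Spec B$ is the fibre product of the classical moduli stack and $\Spec\pi_0B$ over the stack of formal groups. So (i) follows from theorem \ref{affine}. For (ii), the fibre of $E(B)\to E(\pi_0B)$ is the limit of a tower whose layers are spaces of derivations into $\Sigma^n\pi_nB$. Both properties pass to these layers and to their extensions and limits.
\end{proof}

Let $\T$ be the category of classifying spaces of finite abelian groups. We call a map in $\T$ surjective if it is so on $\pi_1$. For $Y\in\T$ let $P(Y)=\tau_{\ge0}\operatorname{map}(\Sigma^\infty_+Y,\Z[2])$, so that $P(BL)\simeq\hat L\oplus\Z[2]$. The functor $P$ identifies $\T^\op$ with the category of $\Z$-modules under $\Z[2]$ with finite discrete cofibre. It takes pull-backs along surjections to push-outs.

Let $\M(Y)$ classify elliptic curves $E$ with a map $t:P(Y)\to E$ that restricts to an orientation on $\Z[2]$. Thus $\M(BL)$ is the stack $\Hom(\hat L,E)$, finite flat over $\M$. We extend this to disjoint unions and write $\TMF^Y=\Gamma(\M(Y))$. Rationally $\M(Y)$ is \'etale over $\M$. A pair $(\Lambda,\gamma)$ gives the complex point $\C/\Lambda$, with differential $dz$ and homomorphism
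\[ \hat\gamma:\hat L\to\Hom(\Lambda^\vee,\Q/\Z)\subset\C/\Lambda. \]
Evaluation at these points defines characters, and characters determine classes rationally.

\begin{thm}[\cite{GM,GLP}]\label{genuine}
For $L$ abelian, the functor sending $L/K$ to the dual of the direct image of $\Ocal_{\M(BK)}$ extends uniquely to a symmetric monoidal, colimit preserving functor from $L$-spectra to $\QCoh(\M(BL))$, naturally in $BL\in\T$. For a character $\chi$, it takes $S^0\to S^\chi$ to the pull-back of $\Ocal\to\Ocal(0)$ along evaluation at $\chi$, where $0$ is the zero section of $E$.
\end{thm}

The naive ring $\TMF_L$ is the value of the right adjoint on $\Ocal$. For arbitrary $G$ one puts $\TMF_G=\lim f_*\TMF_L$, the limit being taken over $f:BL\to BG$ in $\T_{/BG}$.

Let $G$ be abelian and $f:Y=BL\to BG$. We write
\[ X(Y)=f_*\TMF_L,\qquad Y_H=Y\times_{BG}BH, \]
so that $X(Y)^H=\TMF^{Y_H}$. Let $a_H$ be the canonical section of the line bundle $\bigotimes_{\chi\ne0}\chi^*\Ocal(0)$ on $\M(BH)$, where $\chi$ runs through $\hat H$. For $Y'$ over $BH$, let $\M_H(Y')\subseteq\M(Y')$ be the open substack where $a_H$ is invertible. This is the locus where $\hat H\to E$ is injective on geometric fibres. It is empty on the components of $Y'$ that do not surject onto $H$.

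Let $\F$ be a family of subgroups that contains all proper subgroups of $H$, but not $H$. Then $E\F$ is $H$-equivalent to the unit sphere in infinitely many copies of $\bigoplus_{\chi\neq0}\chi$. Theorems \ref{affine} and \ref{genuine} therefore give, naturally in $Y$,
\begin{equation}\label{geo}
\begin{split}
\Phi^HX(Y)&=\Gamma(\M_H(Y_H)),\\
T(Y):=\Phi^HF(E\F_+,X(Y))&=(\TMF^{Y_H})^\wedge_{a_H}[a_H^{-1}].
\end{split}
\end{equation}
We abbreviate $\Phi^H=\Phi^HX(BG)$ and $T=T(BG)$. A component of $Y_H$ that surjects onto $H$ contributes a finite flat cover of $\M(BH)$, so $T(Y)=T\otimes_{\Phi^H}\Phi^HX(Y)$.

Finally we recall the Adams operations; compare \cite{Davies}. Let $\Sigma$ be a finite set of primes. The push-out of $P(BL)$ along $\Z[2]\to\Z[\Sigma^{-1}][2]$ splits naturally as
\[ \bigoplus_{\ell\in\Sigma}\hat L_{(\ell)}\ \oplus\ P(BL)[\Sigma^{-1}]. \]
By lemma \ref{points}(ii) it may replace $P(BL)$ in the definition of $\M(BL)[\Sigma^{-1}]$. It is a module over $\prod_{\ell\in\Sigma}\Z_\ell\times\Z[\Sigma^{-1}]$. Let $\psi^\ell$ be the unit of this ring that is $1$ in $\Z_\ell$ and $\ell$ in all other factors. The free abelian group $\Delta_\Sigma$ on these units acts on the diagram $\M(-)[\Sigma^{-1}]$, and hence on the global ring $\TMF[\Sigma^{-1}]$, compatibly with enlarging $\Sigma$. The operation $\psi^\ell$ keeps the elliptic curve, multiplies the orientation by $\ell$, and multiplies $\hat L\to E$ by a unit modulo $|L|$.

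\section{Free normed rings}\label{free}

Let $\mathbb L$ be the left adjoint of $U$. The next lemma is essentially in \cite{Wimmer}. We include the argument because we need it integrally.

\begin{lem}\label{freeformula}
For a naive $G$-ring $X$, the diagram $\Phi\mathbb LX$ is the left Kan extension of $G/K\mapsto\Phi^KX$ from the maximal subgroupoid of the orbit category. That is,
\[ \Phi^H\mathbb LX\simeq\bigotimes_{(K)\le H}(\Phi^KX)_{hW_HK}, \]
with homotopy orbits formed in ring spectra.
\end{lem}

\begin{proof}
Both sides preserve sifted colimits, so we may take $X$ free on a $G$-spectrum $Z$. Then $\mathbb LX=\bigoplus_n(E_G\Sigma_n)_+\wedge_{\Sigma_n}Z^{\wedge n}$ by \cite[Appendix B]{HHR}. Its geometric $H$-fixed points are the colimit of $\Phi^H(Z^{\wedge S})$ over the groupoid of finite $H$-sets $S$. The diagonal equivalences, which also define the geometric norms, identify $\Phi^H(Z^{\wedge S})$ with the tensor product of the spectra $\Phi^KZ$ over the orbits $H/K$ of $S$. The groupoid of finite $H$-sets is the free symmetric monoidal groupoid on the groupoid of orbits. So the colimit is the free ring spectrum on $\bigoplus_{(K)}(\Phi^KZ)_{hW_HK}$.
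\end{proof}

Let $X$ be any diagram of naive $G$-rings. For a family $\F$ put $X_\F=F(E\F_+,X)$, and let $\R_\F$ be the space of lifts of $X_\F$ to a diagram of normed rings. Suppose that the family $\F'$ is obtained from $\F$ by adding the conjugacy class of $H$. For $R\in\R_\F$ put
\[ \partial R=\colim_{G/K\to G/H}\Phi^KR, \]
where the colimit is over the non-invertible maps of orbits. The geometric norms give a $W_GH$-equivariant map $\nu:\partial R\to\Phi^HX_\F$. For groups of prime order the following description is due to Yang \cite{Yang}.

\begin{prop}\label{glue}
The fibre over $R$ of the completion map $\R_{\F'}\to\R_\F$ is the space of $W_GH$-equivariant lifts of $\nu$ to a map of diagrams $\partial R\to\Phi^HX$. The lift belonging to a point of the fibre is given by its geometric norms.
\end{prop}

\begin{proof}
All constructions below are functorial, so we suppress the diagram. The free normed ring functor on $\F$-torsion $G$-spectra has the right adjoint $E\F_+\wedge-$. Let $Q\to R$ be the realization of the resulting comonad resolution. It is an $\F$-equivalence, because the right adjoint preserves realizations and splits the resolution. Since $Q$ is a colimit of free rings on $\F$-torsion spectra, $\Map(Q,-)$ inverts $\F$-equivalences. By lemma \ref{freeformula}, $\Phi Q$ is left Kan extended from the orbits with isotropy in $\F$. Thus $\Phi^HQ=\partial R$.

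Let $\mathcal A$ be the category of $\F$-equivalences $Q\to R'$ with $R'$ normed and $\F'$-complete. Let $\mathcal B$ be the category of $\F$-equivalences $UQ\to X'$ with $X'$ naive and $\F'$-complete. We claim that $U:\mathcal A\to\mathcal B$ is an equivalence.

For $X'\in\mathcal B$ consider $R''=Q\otimes_{\mathbb LUQ}\mathbb LX'$. If $J\in\F'$, all proper subgroups of $J$ lie in $\F$. In the formula of lemma \ref{freeformula} their factors are therefore the same for $UQ$ and for $X'$, and they cancel in the push-out. Hence $\Phi^JX'\to\Phi^JR''$ is an equivalence. So $X'\mapsto R''_{\F'}$ is a left adjoint of $U$ with invertible unit. As $U$ is conservative, the claim follows.

An $\F$-equivalence $R'\to R$ admits a contractible space of lifts $Q\to R'$. Conversely, $Q\to R$ extends uniquely over every $\F$-equivalence $Q\to R'$, because $R$ is $\F$-complete; the same holds for naive rings. The claim thus identifies the fibre in question with the space of naive lifts of $UQ\to X_\F$ to $X_{\F'}$.

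Let $\rho$ be right adjoint to $\Phi^H$, regarded as a functor to spectra with $W_GH$-action. There is the usual fracture square
\[
\begin{CD}
X_{\F'} @>>> \rho\Phi^HX\\
@VVV @VVV\\
X_\F @>>> \rho\Phi^HX_\F .
\end{CD}
\]
It is cartesian because $\rho$ and $\Phi^H$ are inverse equivalences between spectra with $W_GH$-action and $\F'$-complete, $\F$-acyclic $G$-spectra. The proposition follows by adjunction.
\end{proof}

\section{The isogeny norm}\label{norm}

Let $G$ be abelian, $Y\in\T_{/BG}$ and $K\le H\le G$. A point of $\M_H(Y_H)$ consists of a curve $E$, a component $Y'$ of $Y_H$, and a map $t:P(Y')\to E$. The group
\[ C=\widehat{H/K}=\operatorname{fib}(P(BH)\to P(BK)) \]
acts freely on $E$ by translation, so the quotient $E/C$ is an elliptic curve. The map $E\to E/C$ is \'etale and thus takes orientations to orientations. Since $P(Y'\times_{BH}BK)=P(Y')/C$, we obtain a map
\[ q:\M_H(Y_H)\to\M_K(Y_K),\qquad (E,t)\mapsto(E/C,\,t/C). \]
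By \eqref{geo} it induces $q^*:\pi_*\Phi^KX(Y)\to\pi_*\Phi^HX(Y)$. On rational homotopy groups these maps are transitive, are natural in $Y$, and commute with $G$ and with the Adams operations.

\begin{defn}
A normed structure on $X(Y)$, or on its completion at a family containing $H$, is \emph{isogenous at $H$} if $\nu_K^H=q^*$ on rational homotopy groups for all $K\le H$. It is \emph{isogenous} if this holds for every $H$.
\end{defn}

\begin{lem}\label{char}
A normed structure on $X(Y)$ is isogenous if and only if \eqref{iso} holds for all coverings $Y_K\to Y_H$. In that case its direct image along any map $BG\to BG'$ in $\T$ is isogenous.
\end{lem}

\begin{proof}
A pair $(\Lambda,\gamma)$ for $Y_H$ defines a point of $\M_J(Y_J)$, where $J$ is the image of $\Lambda^\vee$ in $H$. The pull-back of $Y_K\to Y_H$ has one component for each element of $H/JK$. On each of them, $\Lambda_i^\vee$ is the kernel of $\Lambda^\vee\to J/(J\cap K)$, so $\C/\Lambda_i$ is the quotient of $\C/\Lambda$ used in the definition of $q$. Hence \eqref{iso} is formula \eqref{dc} with $q^*$ in place of $\nu$.

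Conversely, $\varphi_K$ is rationally surjective. So the case $J=H$ of \eqref{iso}, for all spheres $W$, determines $\nu_K^H$ rationally in non-negative degrees, and hence in all degrees by periodicity. The last statement holds because the norms of a direct image are norms of the original ring.
\end{proof}

From now on we invert a non-empty finite set $\Sigma$ of primes, and we fix a non-trivial subgroup $\Delta\le\Delta_\Sigma$. Given a map $B\tilde G\to BG$ in $\T$, we regard $X$ as a $\Delta$-equivariant diagram
\[ X:(\T_{/B\tilde G})^\op\to\E^G. \]

\begin{thm}\label{unique}
The space of $\Delta$-equivariant lifts of this diagram to $\N^G$ with isogenous values is contractible.
\end{thm}

\begin{proof}[Proof of theorems \ref{main} and \ref{formula}]
We first consider abelian groups. A family $R_G$ with coherent maps $R_G\to f_*R_L$ is the same as a collection of functors $(\T_{/BG})^\op\to\N^G$, $f\mapsto f_*R_L$, natural in $BG$. This is the end formula for lax limits \cite{GHN}. Written as a limit over the twisted arrow category, the category of such families is
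\[ \lim_{B\tilde G\to BG}\operatorname{Fun}\bigl((\T_{/B\tilde G})^\op,\N^G\bigr). \]
The same holds for naive rings, and the condition on injective maps is detected by $U$. So the space of $\Delta$-equivariant ultra-commutative structures on $\TMF[\Sigma^{-1}]$ is the limit of the spaces of lifts of the diagrams $X$. By lemma \ref{char} the isogenous lifts form a subdiagram, whose limit consists of the structures satisfying \eqref{iso}. This limit is contractible by theorem \ref{unique}.

For arbitrary $G$ put $R_G=\lim f_*R_L$ over $\T_{/BG}$. This relative right Kan extension lifts $\TMF_G$. It is the only extension that does so, because $U$ is conservative and preserves limits. Every $\gamma:B\Lambda^\vee\to Y$ factors through an object of $\T$, and norms commute with pull-back, so \eqref{iso} holds in general. Taking $\Delta=\Delta_\Sigma$ proves the second part of theorem \ref{formula}.

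Write $R_\Sigma$ for the ultra-commutative ring so obtained. Both $R_{\{2\}}[1/3]$ and $R_{\{2,3\}}$ are structures on $\TMF[1/6]$ that satisfy \eqref{iso} and are equivariant for $\Delta=\langle\psi^2\rangle$. They are therefore equivalent over the identity of $\TMF[1/6]$. The same is true of $R_{\{3\}}[1/2]$ and $R_{\{2,3\}}$. The pull-back
\[ R_{\{2\}}\times_{R_{\{2,3\}}}R_{\{3\}} \]
is an ultra-commutative ring with underlying global ring $\TMF$. It satisfies \eqref{iso}, since that is a rational condition.
\end{proof}

Theorem \ref{unique} rests on two propositions. Fix $K<H\le G$. For a $\Phi^H$-algebra $B$ put $B(Y)=B\otimes_{\Phi^H}\Phi^HX(Y)$. Let $I_K(B)$ be the space of maps of diagrams $\Phi^KX(-)\to B(-)$ whose effect on rational homotopy groups is $q^*$ followed by the map induced by $\Phi^H\to B$.

\begin{prop}\label{rigidity}
The spaces $I_K(\Phi^H)^{h\Delta}$ and $I_K(T)^{h\Delta}$ are contractible.
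\end{prop}

\begin{prop}\label{congruence}
Let $\F$ contain the proper subgroups of $H$, but not $H$. Let $R$ be a normed lift of the diagram $X_\F$ that is isogenous at all members of $\F$. Then its geometric norm $\nu_K^H:\Phi^KX(-)\to T(-)$ lies in $I_K(T)$.
\end{prop}

\begin{proof}[Proof of theorem \ref{unique}]
Let $\R'_\F$ be the space of $\Delta$-equivariant lifts of $X_\F$ that are isogenous at all members of $\F$. It is contractible for the empty family. We add one subgroup $H$ at a time.

Let $R\in\R'_\F$ and let $B$ be $\Phi^H$ or $T$. The space of $\Delta\times G/H$-equivariant maps $\partial R\to B(-)$ is the $G/H$-homotopy fixed point space of a limit. The terms of this limit are the spaces $\Map(\Phi^KX,B(-))^{h\Delta}$, indexed by the non-invertible maps $G/K\to G/H$. Since $R$ is isogenous at the proper subgroups of $H$, the spaces $I_K(B)^{h\Delta}$ and their $G$-translates form a subdiagram. Let $\mathcal I(B)$ be the resulting subspace. It is contractible by proposition \ref{rigidity}.

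By proposition \ref{congruence}, $\nu$ lies in $\mathcal I(T)$. By proposition \ref{glue}, the fibre of $\R'_{\F'}\to\R'_\F$ over $R$ is the fibre of $\mathcal I(\Phi^H)\to\mathcal I(T)$ over $\nu$. It is therefore contractible.
\end{proof}

\section{Rigidity}\label{rigid}

In this section we prove proposition \ref{rigidity}. Call a $\Phi^H$-algebra $B$ \emph{good} if it is even periodic with torsion-free homotopy groups. It carries a tautological curve $E$ with a map $t:P(BH)\to E$.

Let $\K$ be the category of objects of $\T$ with a surjection to $BH$. For $Y\in\K$ put
\[ Z_B(Y)=\Spec B\times_{\M(BH)}\M(Y),\qquad Z'(Y)=\M_K(Y\times_{BH}BK). \]
The construction of section \ref{norm} is a natural transformation $q:Z_B\to Z'$. Let $J(B)\subseteq\Nat_\K(Z_B,Z')$ consist of the transformations that agree with $q$ on the rational homotopy groups of the rings of functions. In particular $J(B)$ is non-empty.

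\begin{lem}\label{reduce}
For good $B$ there is a natural equivalence $I_K(B)\simeq\prod_yJ(B_y)$. Here $y$ runs through the components of $B\tilde G\times_{BG}BH$ that surject onto $H$, and $\Spec B_y=Z_B(y)$.
\end{lem}

\begin{proof}
By \eqref{geo} and lemma \ref{points}(i), maps $\Phi^KX(-)\to B(-)$ are natural transformations $\Spec B(Y)\to\M_K(Y_K)$.

Consider the forgetful functor $\coprod_y\K_{/y}\to\T_{/B\tilde G}$. Its comma category over $Y$ is a disjoint union of categories with terminal objects, and these objects are the components of $Y_H$ that surject onto $H$. So $\Spec B(-)$ is the left Kan extension of $Z_B$. For $Y\in\K_{/y}$, the stack $Z'(Y)$ is open and closed in $\M_K(Y_K)$. The transformations in $I_K(B)$ land in it, since idempotents of $\pi_0B(Y)$ are detected rationally. We are left with transformations $Z_B\to Z'$ on each $\K_{/y}$.

The forgetful functor $\K_{/y}\to\K$ has the right adjoint $y\times_{BH}-$. So these transformations correspond to transformations $Z_B(y\times_{BH}-)\to Z'$ on $\K$. Finally, $Z_B(y\times_{BH}Y)=Z_{B_y}(Y)$.
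\end{proof}

\begin{lem}\label{triples}
The space $\Nat_\K(Z_B,Z')$ is the space of triples $(E',t',F)$, where $(E',t')$ is a $B$-point of $\M_K(BK)$ and $F:E^t\to E'^t$ is a homomorphism under $P(BH)^t$.
\end{lem}

\begin{proof}
Evaluation at the terminal object $BH$ gives $(E',t')$. Put $P=P(BH)$. We have $P(Y\times_{BH}BK)=P(Y)\amalg_PP(BK)$. So the remaining datum is a transformation
\[ \Map_{P/}(P(Y),V)\to\Map_{P/}(P(Y),V'),\qquad V=E(B'),\quad V'=E'(B'), \]
natural in $Y\in\K$ and in the $B$-algebra $B'$.

Sending $Y$ to $M=P(Y)/P$ identifies $\K^\op$ with the category of finite abelian groups $M$ with a map to $P[1]$. The source above becomes $\Map_{/P[1]}(M,V/P)$. Write $h(Q)$ for the presheaf $\Map(-,Q)$ on finite abelian groups. The transformation is then a map $h(V/P)\to h(V'/P)$ over $h(P[1])$.

Now $h(Q)=h(Q^t)$. The functor $h$ is fully faithful on connective torsion $\Z$-modules by the Gabriel--Popescu theorem \cite[Theorem C.2.1.6]{SAG}, since finite groups generate this separated Grothendieck prestable category. The fibre of $P\to P\otimes\Q$ is connective, so $(V/P)^t=V^t/P^t$ and $P[1]^t=P^t[1]$. Hence the transformation is a map $V^t\to V'^t$ under $P^t$, natural in $B'$.
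\end{proof}

\begin{lem}\label{padic}
If $B$ is good and $p$-complete, then $J(B)$ is contractible.
\end{lem}

\begin{proof}
The cofibre of $P(BK)^t\to P(BK)$ is $\Q[2]$. By lemma \ref{points}(ii), a map $t':P(BK)\to E'$ is therefore the same as a map $P(BK)^t\to E'^t$. So $t'$ and $F$ together amount to a homomorphism $u$ to $E'^t$ from the push-out of \'etale sheaves
\[ E^t\amalg_{P(BH)^t}P(BK)^t=E^t/C=(E/C)^t. \]
The conditions on $t'$ select a union of components.

A point of $J(B)$ induces the same homomorphisms as $q$ from $\pi_0(B\otimes\Gamma Z'(Y))$ to $\pi_0\Gamma Z_B(Y)$, because the target is torsion-free. By lemma \ref{points}(i) it agrees with $q$ on underlying classical stacks. This means that the reduction of $u$ to $\pi_0B$ is induced by an isomorphism from $E/C$ to $E'$ over $\pi_0B$, necessarily unique. By flatness $u$ is an equivalence.

The space of all pairs $(E',u)$ with this property is contractible. Indeed, the $\ell$-divisible groups for $\ell\ne p$ are \'etale and lift uniquely, and for the $p$-divisible group we have theorem \ref{ST}. Thus $J(B)$ is a non-empty union of components of a contractible space.
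\end{proof}

\begin{lem}\label{rational}
Let $B$ be a good rational algebra with compatible $\Delta$-action, and suppose that a subgroup of finite index acts trivially on $\pi_0B$. Then $J(B)^{h\Delta}$ is contractible.
\end{lem}

\begin{proof}
The ring $\TMF\otimes\Q$ is obtained from the free rational ring spectrum on $c_4$ and $c_6$ by inverting the discriminant. So $\M(B)$ is a union of components of $\Omega^{\infty+8}B\times\Omega^{\infty+12}B$. These components are simply connected, because $B$ is even.

Each $Z'(Y)$ is rationally \'etale over $\M$. Hence $\Nat_\K(Z_B,Z')\to\M(B)$ has discrete fibres, whose points are distinguished by their effect on homotopy groups. It follows that $J(B)$ maps by an equivalence onto one component of $\M(B)$. So $J(B)$ is simply connected, and
\[ \pi_nJ(B)=\pi_{n+8}B\oplus\pi_{n+12}B\qquad(n\ge1). \]

Choose $\psi\ne1$ in $\Delta$ that acts trivially on $\pi_0B$. It acts on $\pi_{2w}\TMF\otimes\Q$ by $\lambda^w$, for a positive rational number $\lambda\ne1$. It acts on $\pi_{2w}B$ by the same scalar, since $\pi_*B$ is generated over $\pi_0B$ by the image of $\pi_*\TMF$. The action on $J(B)$ is by conjugation, so on $\pi_{2m}J(B)$ it is multiplication by $\lambda^m$. Thus $\psi-1$ is invertible on all homotopy groups of $J(B)$, and $J(B)^{h\langle\psi\rangle}$ is contractible. Taking homotopy fixed points for $\Delta/\langle\psi\rangle$ gives the lemma.
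\end{proof}

\begin{proof}[Proof of proposition \ref{rigidity}]
Choose $\ell\in\Sigma$. Let $A$ be the ring of functions on the stack of oriented curves with full level $\ell^2$ structure. This stack is affine, and $A$ is a faithful Galois extension of $\TMF[\Sigma^{-1}]$ with group $\Gamma_0=GL_2(\Z/\ell^2)$ \cite{MM}. The group $\Delta\times\Gamma_0$ acts on it. For $B_0=\Phi^H$ or $T$, put $B=B_0\otimes_\TMF A$. Galois descent gives $I_K(B_0)=I_K(B)^{h\Gamma_0}$. By lemma \ref{reduce} it suffices to show that each $J(B_y)^{h\Delta}$ is contractible.

Write $y=BL$, and let $S$ be the ring of functions on $\Hom(\hat L,E)$ over $\pi_0A$. It is noetherian and flat over $\pi_0A$. By \eqref{geo}, $B_y$ is even periodic, and $\pi_0B_y$ is $S[a_H^{-1}]$ or $S^\wedge_{a_H}[a_H^{-1}]$. So $B_y$ is good, and a subgroup of finite index in $\Delta$ acts trivially on its $\pi_0$.

The same is then true of $\hat B=\prod_p(B_y)^\wedge_p$. Since $Z_B(Y)$ is finite flat over $\Spec B$, the arithmetic square gives
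\[ J(B_y)=\Bigl(\prod_pJ\bigl((B_y)^\wedge_p\bigr)\Bigr)\times_{J(\hat B\otimes\Q)}J(B_y\otimes\Q). \]
All three terms have contractible $\Delta$-homotopy fixed points, by lemmas \ref{padic} and \ref{rational}.
\end{proof}

\section{The Frobenius congruence}\label{frob}

In this section we prove proposition \ref{congruence}. The ring $T(Y)$ is a product over the components $Y'$ of $Y_H$ that surject onto $H$, and the projection onto such a factor goes through $T(Y')$. We may therefore assume that $Y=BL$, where $L$ has image $H$ in $G$, and project to the factor belonging to the component $Y\subseteq Y_H$. Write $L_J$ for the preimage of $J\le H$.

Choose $N\ge3$ prime to $|H|$. It is invertible in $T$. Indeed, $|H|$ acts invertibly on $X/N$, so the $\F$-completion of $X/N$ has trivial geometric $H$-fixed points. Let $A$ now be the ring of functions on the stack of oriented curves with full level $N$ structure. It is a direct factor of $\TMF^{BV}[1/N]$, where $V=(\Z/N)^2$. The map $T(Y)\to T(Y)\otimes_\TMF A$ is injective on rational homotopy groups, so we may test the proposition there. Note that $q$ transports level $N$ structures.

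Let $(E,\alpha)$ be the universal classical curve with level structure over $A_0=\pi_0A$. Tensor products without subscript are over $A_0$. For a finite abelian group $M$, let $O_M$ be the ring of functions on $\Hom(\hat M,E)$. Put
\[ \hat S=(O_L)^\wedge_{a_H},\qquad T_0=\hat S[a_H^{-1}],\qquad D=\operatorname{im}(\hat S\to T_0). \]
Then $T_0$ is the $\pi_0$ of the factor under consideration. The ring $D$ is noetherian and carries the tautological homomorphism $s:\hat L\to E$. The section $a_H$ is a non-zero-divisor on $\Spec D$, and it vanishes at all closed points.

Consider the normed rings $R_M=R(Y\times BV\times BM)[1/N]$. The ring $\pi_0^eR_M$ has a direct factor $O_{L_e}\otimes O_M$, on which $H$ acts trivially. The ring $\pi_0^HR_M$ maps to $\hat S\otimes O_M$. Extending elements by zero and applying $N_e^H$ gives maps
\[ n_M:O_{L_e}\otimes O_M\to D\otimes O_M\subseteq T_0\otimes O_M, \]
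natural in $M$. They are restrictions of $\nu_e^H$, so they are additive and multiplicative.

\begin{lem}\label{closed}
Let $x$ be a closed point of $\Spec D$, with residue field $k$. Let $\hat J$ be the image of $\hat H$ in $E(k)$, where $J\le H$. Then $k$ has characteristic $p>0$, the index $r=(H:J)$ is a power of $p$, and
\[ n_M(b)=(q^*b)^r\quad\text{in }k\otimes O_M, \]
where $q$ is the quotient by $\hat J$.
\end{lem}

\begin{proof}
Since $a_H$ vanishes at $x$, we have $J\ne H$. Suppose that an element of $\hat H$, of prime order invertible in $k$, maps to zero at $x$. Then it maps to zero in a neighbourhood of $x$, and $a_H$ vanishes there, which is impossible. This proves the first two claims.

Evaluation at $x$ factors through $\varphi_J$. By \eqref{dc}, $\varphi_JN_e^H(b)=\nu_e^J(b)^r$. The norm $\nu_e^J$ agrees with $q^*$ rationally, by hypothesis. It agrees integrally on the factors we consider, since they are torsion-free.
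\end{proof}

In particular the idempotent $n_M(1)$ equals $1$ modulo the radical, so $n_M$ is a ring homomorphism. For trivial $M$ it classifies a triple $(E',\alpha',s':\hat L_e\to E')$ over $D$. Naturality in $M$ gives a homomorphism $F:E^t\to E'^t$ over $D$. Naturality for the diagonal $Y\to Y\times BL$ gives
\begin{equation}\label{diag}
F\circ s=s'\circ(\hat L\to\hat L_e).
\end{equation}

\begin{lem}\label{kernel}
Over $T_0$ we have $(E',\alpha',s')=(E/\hat H,\alpha,s/\hat H)$, and $F$ is induced by the quotient map.
\end{lem}

\begin{proof}
By lemma \ref{closed}, the reduction of $F$ at $x$ is induced by the isogeny
\[ E_k\to E_k/\hat J\to(E_k/\hat J)^{(r)}=E'_k, \]
whose second map is the relative Frobenius. This isogeny has degree $|H|$ and takes $\alpha$ to $\alpha'$. Its effect on $p$-divisible groups is lifted by $F$. By the classical Serre--Tate theorem and Grothendieck's existence theorem, it lifts to an isogeny $\theta:E\to E'$ of degree $|H|$ over the completed local ring $\hat D_x$. By \'etale rigidity, $\theta$ induces all of $F$ and takes $\alpha$ to $\alpha'$.

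Over $\hat D_x\otimes_DT_0$ the group $\hat H$ is a closed subgroup of $E$ of order $|H|$. By \eqref{diag} it lies in the kernel of $\theta$, so it is the kernel. Hence $n_M$ and $q^*$ agree over this ring. The lemma follows because $T_0\to\prod_x\hat D_x\otimes_DT_0$ is injective.
\end{proof}

\begin{lem}\label{bott}
The maps $\nu_e^H$ and $q^*$ agree on $\pi_2A=\omega_E$.
\end{lem}

\begin{proof}
The Bott map is natural, so $q^*$ is the pull-back of differentials along $\theta$. Let $R_1$ denote $R_M$ for trivial $M$. For a finite complex $W$, the normed ring $F(W_+,R_1)$ gives in the same way a map $A^0(W)\to D\otimes A^0(W)$, natural in $W$. For $W=S^2$ it recovers $\nu_e^H$ on $\pi_2A$.

Let $W_n=S^1\cup_ne^2$ be the $2$-skeleton of $BC_n$. Its inclusion in $BC_n=\Map_\T(*,BC_n)$ gives a map of normed rings $R_{C_n}\to F(W_{n+},R_1)$. This induces
\[ O_{C_n}\to A^0(W_n)=A_0\oplus\pi_2A/n. \]
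The composite $W_n\to BC_n\to K(\Z,2)\to E(A)$ is the pinch map $W_n\to S^2$ followed by the orientation. So on the augmentation ideal $I$ of $O_{C_n}$, the displayed map is $I\to I/I^2=\omega_E/n$ followed by the Bott isomorphism.

Given $b\in\omega_E$, choose $\tilde b\in I$ with the same class modulo $n$. Then $b\in A^0(S^2)$ and $\tilde b$ have the same image in $A^0(W_n)$, and so do their norms. The norm of $\tilde b$ is $F^*\tilde b$. Hence $\nu_e^H(b)\equiv\theta^*b$ modulo $n$ in $\hat D_x\otimes\omega_E$. This holds for every power $n$ of $p$, so the two are equal. We conclude as in lemma \ref{kernel}.
\end{proof}

\begin{proof}[Proof of proposition \ref{congruence}]
By periodicity, lemmas \ref{kernel} and \ref{bott} settle the case $K=e$. For general $K<H$ we have $\nu_K^H\nu_e^K=\nu_e^H$, and $\nu_e^K=q^*$ rationally. So $\nu_K^H$ respects the idempotents that select our factors, and it suffices to compare it with $q^*$ on $\pi_0\otimes\Q$. The source is then \'etale over the corresponding ring for $K=e$, on which the two maps agree. It is therefore enough to compare them at the geometric points of $\Spec(T_0\otimes\Q)$.

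At such a point, $\nu_K^H$ gives a curve $E''$ with level structure, a homomorphism $s'':\hat L_K\to E''$ that is injective on $\hat K$, and a homomorphism $F'':E^t\to E''^t$. As in \eqref{diag}, $F''\circ s$ is the composite $\hat L\to\hat L_K\to E''$. By the case $K=e$ we have $E''/\hat K=E/\hat H$, compatibly with level structures, and $F''$ lifts the isogeny $E\to E/\hat H$ on torsion points.

In characteristic zero it follows that this isogeny lifts to an isogeny $E\to E''$ inducing $F''$. Its kernel is contained in $\hat H$, so it is the kernel $C$ of $\hat H\to\hat K$. Thus $E''=E/C$ and $s''=s/C$. The level structures agree because $N$ is prime to $|H|$. This is the point given by $q$.
\end{proof}

\section{The elliptic Tambara functor}\label{wittsec}

\begin{proof}[Proof of theorem \ref{witt}]
By theorem \ref{main}, $G/H\mapsto\pi_0^H\TMF$ is a Tambara functor. Its value at $G/e$ is $\pi_0\TMF$, with trivial action. Brun's theorem for rings with trivial action \cite{Brun1} gives the ring homomorphism
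\[ t(x)={\sum}'_{K\le G}\operatorname{tr}_K^GN_e^K(x_K), \]
where the sum has one term for each conjugacy class.

Let $\gamma$ have image $H$. Evaluation at $(\Lambda,\gamma)$ factors through $\varphi_H$, and so it kills transfers from proper subgroups of $H$. By the double coset formula, the summand indexed by $K$ therefore contributes one term for each element of $(G/K)^H$. The covering $*\to BK$ pulls back to $|K|/|H|$ copies of $B\Lambda_\gamma^\vee$, so by \eqref{iso} each term equals $x_K(\Lambda_\gamma)^{|K|/|H|}$. Hence
\[ t(x)(\Lambda,\gamma)={\sum}'_{K}|(G/K)^H|\,x_K(\Lambda_\gamma)^{|K|/|H|}=\phi_H(x)(\Lambda_\gamma).\qedhere \]
\end{proof}

The same computation describes the power operations. For $x\in\pi_0\TMF$ let $P_n(x)\in\pi_0^{\Sigma_n}\TMF$ be the norm from $\Sigma_{n-1}$ to $\Sigma_n$ of the inflation of $x$. A homomorphism $\gamma:\Lambda^\vee\to\Sigma_n$ is an action on $n$ letters, and \eqref{iso} has one factor for each orbit. The exponential formula for permutation actions then gives
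\[ \sum_{n\ge0}\frac{z^n}{n!}\sum_\gamma P_n(x)(\Lambda,\gamma)=\exp\Bigl(\sum_{m\ge1}\frac{z^m}{m}\sum_{(\Lambda':\Lambda)=m}x(\Lambda')\Bigr). \]
The inner sums on the right are the Hecke operators. This is Ganter's form \cite{Ganter1} of the product formula of Dijkgraaf, Moore, Verlinde and Verlinde, now for operations on $\TMF$ itself.

\begin{thebibliography}{99}

\bibitem{Ando} M. Ando, Isogenies of formal group laws and power operations in the cohomology theories $E_n$, Duke Math. J. 79 (1995).

\bibitem{AHS} M. Ando, M. J. Hopkins and N. P. Strickland, The sigma orientation is an $H_\infty$ map, Amer. J. Math. 126 (2004).

\bibitem{BDL} W. Balderrama, J. M. Davies and S. Linskens, An algebraic model for rational ultracommutative rings, arXiv:2605.06515.

\bibitem{BBS} T. Barthel, D. Berwick-Evans and N. Stapleton, Power operations in the Stolz--Teichner program, Geom. Topol. 26 (2022).

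\bibitem{Brun1} M. Brun, Witt vectors and Tambara functors, Adv. Math. 193 (2005).

\bibitem{Brun2} M. Brun, Witt vectors and equivariant ring spectra applied to cobordism, Proc. London Math. Soc. 94 (2007).

\bibitem{Davies} J. M. Davies, Constructing and calculating Adams operations on dualisable topological modular forms, preprint.

\bibitem{DS} A. Dress and C. Siebeneicher, The Burnside ring of profinite groups and the Witt vector construction, Adv. Math. 70 (1988).

\bibitem{Ganter1} N. Ganter, Orbifold genera, product formulas and power operations, Adv. Math. 205 (2006).

\bibitem{Ganter2} N. Ganter, Power operations in orbifold Tate $K$-theory, Homology Homotopy Appl. 15 (2013).

\bibitem{GHN} D. Gepner, R. Haugseng and T. Nikolaus, Lax colimits and free fibrations in $\infty$-categories, Doc. Math. 22 (2017).

\bibitem{GLP} D. Gepner, S. Linskens and L. Pol, Global 2-rings and genuine refinements, preprint (2024).

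\bibitem{GM} D. Gepner and L. Meier, On equivariant topological modular forms, Compos. Math. 159 (2023).

\bibitem{HH} M. A. Hill and M. J. Hopkins, Equivariant multiplicative closure, Contemp. Math. 620 (2014).

\bibitem{HHR} M. A. Hill, M. J. Hopkins and D. C. Ravenel, On the nonexistence of elements of Kervaire invariant one, Ann. of Math. 184 (2016).

\bibitem{LLP} T. Lenz, S. Linskens and P. P\"utzst\"uck, Norms in equivariant homotopy theory, preprint (2025).

\bibitem{LNP} S. Linskens, D. Nardin and L. Pol, Global homotopy theory via partially lax limits, Geom. Topol. 29 (2025).

\bibitem{Ell1} J. Lurie, Elliptic cohomology I: Spectral abelian varieties, preprint.

\bibitem{Ell2} J. Lurie, Elliptic cohomology II: Orientations, preprint.

\bibitem{Ell3} J. Lurie, Elliptic cohomology III: Tempered cohomology, preprint.

\bibitem{SAG} J. Lurie, Spectral algebraic geometry, preprint.

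\bibitem{MM} A. Mathew and L. Meier, Affineness and chromatic homotopy theory, J. Topol. 8 (2015).

\bibitem{Schwede} S. Schwede, Global homotopy theory, Cambridge University Press, 2018.

\bibitem{Tambara} D. Tambara, On multiplicative transfer, Comm. Algebra 21 (1993).

\bibitem{Ullman} J. Ullman, Tambara functors and commutative ring spectra, preprint (2013).

\bibitem{Wimmer} C. Wimmer, A model for genuine equivariant commutative ring spectra away from the group order, preprint (2019).

\bibitem{Yang} L. Yang, On normed $E_\infty$-rings in genuine equivariant $C_p$-spectra, preprint (2023).

\end{thebibliography}

\end{document}
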